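\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{Expanding embeddings of sets of small area:\\ the sponge problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Guth's sponge problem, which asks whether a set of sufficiently small volume can be embedded in the unit ball by a map that shortens no curve. We give a positive answer for compact subsets of the plane, and hence for bounded open sets with negligible boundary. A neighbourhood of any compact set $E\subset\R^2$ of positive area has a smooth expanding embedding in a square of area $C|E|$, with $C$ universal. The construction resembles the test maps used by Henao and Serfaty in cavitation. We cut the set into pieces, open for each piece a cavity of prescribed area, and fill that cavity by induction. The area wasted at each generation is paid for by a strictly concave function of the density, so the estimate contains no logarithmic factor.
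\end{abstract}

\section{Introduction}

\subsection{Motivation}

A smooth embedding $\varphi$ of an open set $U\subset\R^n$ in $\R^n$ is called \emph{expanding} if $|\nabla\varphi(x)\xi|\ge|\xi|$ for all $x\in U$ and $\xi\in\R^n$. Such a map may bend and stretch $U$, but it may not compress it in any direction. A sponge can be squeezed to a small size in this way because it consists mostly of holes. Guth asked whether small volume is all that is needed: \emph{is there $\ep_n>0$ such that every open set of volume less than $\ep_n$ has an expanding embedding in the unit ball?} This is known as the sponge problem. It arose in connection with his width-volume inequality \cite{Gu07}, which a positive answer would explain geometrically; see also \cite{Gu17}. To our knowledge it has remained open in every dimension $n\ge2$, even for smooth bounded domains.

The set $U$ may contain solid parts and thin connections at arbitrarily many scales. The solid parts need room of a definite shape. In the plane the connections cannot cross, so they restrict the ways in which the solid parts can be rearranged. It is natural to cut $U$ into pieces, compress each of them, and pack the results. If a fixed fraction of the area is wasted at each generation, however, the final bound depends on the diameter of $U$.

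A similar difficulty appears in the work of Henao and Serfaty \cite{HS} on cavitation in incompressible solids. They show that two disjoint sets of comparable size, and a third set that barely contains them, cannot all be close to balls \cite[Prop.~1.2]{HS}. In their lower bounds this obstruction is paid for at every scale, which produces a logarithm. In their upper bounds \cite[Sect.~4]{HS} no volume is wasted. They divide the body into subdomains with volumes proportional to those of the cavities, open a cavity along rays inside each subdomain, and correct the remaining mismatch by a theorem of Rivi\`ere and Ye \cite{RY} on the Jacobian equation. This construction, made there for two cavities, resembles a step that we repeat at all scales.

\subsection{Method and main results}

Our main result is the following.

\begin{theorem}\label{th:main}
There is a universal constant $C$ with the following property. For every compact set $E\subset\R^2$ and every $\ep>0$, some open neighbourhood of $E$ has a $C^\infty$ expanding embedding in a square of area $C|E|+\ep$. In particular, there is $\ep_2>0$ such that every bounded open set $U\subset\R^2$ with $|\overline U|<\ep_2$ has an expanding embedding in the unit disc.
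\end{theorem}

Expanding maps do not decrease area, so the bound is optimal up to the value of $C$.

It is convenient to construct the inverse of the embedding, and to replace the set by a weight. Let $R$ be a rectangle and $\rho:R\to(0,1]$ a Lipschitz function. We write
\[
m:=\int_R\rho\,dx,\qquad w:=\int_{\p R}\rho\,ds,
\]
and call $\int\rho\,ds$ the \emph{$\rho$-length} of a curve. The \emph{stretch} of a piecewise linear (PL) map $\psi$ with values in $R$ is $\operatorname{ess\,sup}\rho(\psi)|\nabla\psi|$. The \emph{speed} of a PL map $b$ defined on a polygonal curve is $\operatorname{ess\,sup}\rho(b)|b'|$, the derivative being taken with respect to arclength.

\begin{definition}
We say that $(R,\rho)$ \emph{fits in side $s$} if there is an orientation-preserving PL homeomorphism from a square of side $s$ onto $R$ whose stretch is less than $1$ and whose restriction to the boundary has speed at most $w/s$.
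\end{definition}

\begin{theorem}\label{th:weight}
Every pair $(R,\rho)$ fits in side $C\sqrt{m+w^2}$, with $C$ universal.
\end{theorem}

The proof has three ingredients.
\begin{enumerate}[i)]
\item \emph{Opening cavities} (Proposition \ref{pr:glue}). We cut $R$ along lines of small $\rho$-length and open in the target one square cavity for each piece. Each cavity is mapped onto its piece. The material left between the cavities is mapped to a thin neighbourhood of the cuts. Most of the cavities are small, so the obstruction of \cite{HS} does not apply and almost no area is wasted.
\item \emph{Correcting the areas} (Proposition \ref{pr:jac}). The local averages of $\rho$ may stay nearly constant over a very long range of scales, and we cannot afford to cut at each of them. We cross the whole range with a single map, close to the identity, which gives each subdomain the area that it needs.
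\item \emph{A concave budget} (Proposition \ref{pr:budget}). A rectangle of density $f$ is allowed an area roughly proportional to $m/(1+f^\alpha)$, for a small $\alpha>0$. When the density splits unevenly between the pieces, Jensen's inequality yields a surplus. We cut only when the surplus exceeds the waste.
\end{enumerate}

\subsection{Additional comments and remarks}

We do not solve the problem in dimension $n\ge3$. Lemmas \ref{le:ring} and \ref{le:ACP} below are both two-dimensional. Also, if $\p U$ has positive area, Theorem \ref{th:main} gives the bound $C|\overline U|$ for $U$ itself, and the bound $C|U|$ only for its relatively compact subsets.

Several of the tools come from earlier work. Step ii) is a quantitative version of the theorem of Fischer and Kneuss \cite{FK} on bi-Lipschitz solutions of $\det\nabla\Phi\ge g$ in the plane. Like theirs, it rests on a covering argument of Alberti, Cs\"ornyei and Preiss \cite{ACP}. The equation $\det\nabla\Phi=g$, studied in \cite{DM,RY}, need not have bi-Lipschitz solutions \cite{BK,McM}. These results control areas, and they do not prevent lengths from being contracted. Cutting recursively and reconnecting the pieces through thin channels is a familiar method for graph layouts \cite{Le,Va}.

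\subsection{Plan of the paper}

In Section \ref{se:not} we fix the notation and show how to change boundary values. Sections \ref{se:cav} and \ref{se:jac} contain steps i) and ii). Theorem \ref{th:weight} is proved in Section \ref{se:ind}, and Theorem \ref{th:main} in Section \ref{se:smooth}.

\section{Notation and preliminaries}\label{se:not}

\subsection{General notation}

Squares and rectangles are closed and have sides parallel to the axes. We write $Q_0:=[0,1]^2$, and $\Delta(z,\sigma)$ for the disc of centre $z$ and radius $\sigma$. The norm of a matrix is its operator norm. PL maps are continuous and have finitely many affine pieces. All homeomorphisms preserve orientation, and a homothety is a map $y\mapsto\lambda y+y_0$ with $\lambda>0$. The letters $C$ and $c$ denote positive universal constants.

For a pair $(R,\rho)$ we denote by $\ell$ the length of the longest side of $R$, and we set
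\[
\omega:=\ell\,\Lip(\log\rho).
\]
If $(R,\rho)$ fits in side $s$, it fits in every larger side. Dilating $R$ and the square by the same factor changes neither stretch nor speed.

Since $\rho$ is continuous and positive, a segment or closed polygon of $\rho$-length $\lambda$ has a PL parametrization $b$, by a segment or closed polygon of length $\lambda'$, such that $\lambda/(2\lambda')\le\rho(b)|b'|\le2\lambda/\lambda'$. We call such a parametrization \emph{even}.

\subsection{Changing the boundary values}

\begin{lemma}\label{le:ring}
Let $S\subset S'$ be concentric squares of sides $s$ and $s+2h$, with $0<h\le s$. Let $g:S\to R$ and $b:\p S'\to\p R$ be PL homeomorphisms such that $g|_{\p S}$ and $b$ have speed at most $v$. For every $\ep>0$, the map $b$ extends to a PL homeomorphism $F:S'\to R$ with
\[
\rho(F)|\nabla F|\le(1+\ep)\rho(g)|\nabla g|\ \text{ in }S,\qquad
\rho(F)|\nabla F|\le C_1\Big(v+\frac wh\Big)\ \text{ in }S'\setminus S,
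\]
where $C_1\ge1$ is universal.
\end{lemma}

\begin{proof}
Cut each of the four trapezoids that form $S'\setminus S$ along a diagonal. This gives PL coordinates $(\tau,z)\in\R/\mathbb Z\times[0,1]$ on the ring, with $z=0$ on $\p S$, $z=1$ on $\p S'$, $|\nabla\tau|\le C/s$ and $|\nabla z|\le C/h$. On both boundaries $\tau$ is proportional to arclength.

Let $\beta:\R/\mathbb Z\to\p R$ be an even parametrization. Let $Y_0(\tau)$ and $Y_1(\tau)$ be lifts of $\beta^{-1}\circ g$ and $\beta^{-1}\circ b$ with $|Y_0(0)-Y_1(0)|\le1$. They are increasing, their slopes are at most $Cvs/w$, and $|Y_0-Y_1|\le2$. Between consecutive breakpoints $\tau_i<\tau_{i+1}$, cut $[\tau_i,\tau_{i+1}]\times[0,1]$ along a diagonal and interpolate affinely. We obtain a PL homeomorphism $(\tau,z)\mapsto(Y,z)$ of the annulus, with $0<\p_\tau Y\le Cvs/w$ and $|\p_zY|\le2$.

Put the origin at the centre of $R$. Interpolating in the same way between $(1-\eta)\beta$ and $\beta$ gives a PL homeomorphism $\Gamma$ from $\R/\mathbb Z\times[0,1]$ onto the closure of $R\setminus(1-\eta)R$. As $\eta\to0$ we have, uniformly, $\Gamma(Y,z)\to\beta(Y)$, $\p_Y\Gamma\to\beta'(Y)$ and $\p_z\Gamma\to0$. Define $F:=(1-\eta)g$ in $S$ and $F:=\Gamma(Y,z)$ in the ring. Both estimates hold for small $\eta$, because $\log\rho$ is uniformly continuous and $\rho(\beta)|\beta'|\le2w$.
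\end{proof}

\begin{lemma}\label{le:close}
There is a universal $c_0\in(0,1)$ such that the following hold.
\begin{enumerate}[i)]
\item If a PL homeomorphism from a square of side $s$ onto $R$ has stretch less than $1$ and boundary speed at most $c_0$, then $(R,\rho)$ fits in side $s+Cw$.
\item $(R,\rho)$ fits in side $C\ell\max\rho$.
\item If $\omega\le1$, then $(R,\rho)$ fits in side $Cw$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0:=1/(16C_1)$. In i) we have $w\le4c_0s$, so $h:=4C_1w\le s$. Apply Lemma \ref{le:ring} with $b$ even and $v=4c_0$. The stretch in the ring is then at most $1/2$. For ii), apply i) to the affine map from a square of side $\ell\max\rho/c_0$. If $\omega\le1$ then $\max\rho\le5\min\rho$ and $w\ge2\ell\min\rho$, so iii) follows from ii).
\end{proof}

\section{Opening many cavities}\label{se:cav}

\subsection{The gluing construction}

A \emph{near-square of side $s$} is a set $T=\Phi(Q)$, where $Q$ is a square of side $s$, $\Phi$ is PL, and $\Lip(\Phi-\id)\le\ep_0$. Here $\ep_0$ is a small universal constant.

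\begin{proposition}\label{pr:glue}
There is a universal $\theta_0>0$ such that the following holds for $0<\theta\le\theta_0$. Let $R$ be cut into rectangles $R_j$ by a grid with at most $\theta^{-2}$ rows and at most $\theta^{-2}$ columns. Suppose that $(R_j,\rho)$ fits in side $s_j$, and let $w_j$ be the $\rho$-length of $\p R_j$. Let $T$ be a near-square of side $s$ such that
\begin{equation}\label{eq:G}
\text{\rm(a)}\ \sum_js_j^2\le|T|-\theta^{1/10}s^2,\qquad
\text{\rm(b)}\ \sum_{s_j^2>\theta s^2}s_j^2\le\frac{s^2}{30},\qquad
\text{\rm(c)}\ \sum_jw_j\le\theta^{100}s.
\end{equation}
Then every PL homeomorphism $b:\p T\to\p R$ of speed at most $\theta^{100}$ extends to a PL homeomorphism $T\to R$ of stretch less than $1$.
\end{proposition}

We need two lemmas, which are proved in Section \ref{se:aux}. In both of them $T=\Phi(Q_0)$ is a near-square of side $1$.

\begin{lemma}\label{le:pack}
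Let $\tau>0$ be small. A finite family of squares can be packed in $T$ by translations, provided that its total area is at most $|T|-C\tau$ and that the squares of side greater than $\tau^4$ have total area at most $1/25$.
\end{lemma}

\begin{lemma}\label{le:cav}
Let $E_j\subset Q_0$ and $S_j\subset T$, $1\le j\le N$, be squares of side at least $d$. Suppose that, after each square is enlarged by a margin of width $d$, the squares of each family have disjoint interiors and still lie in $Q_0$ and in $T$, respectively. Then there is a PL homeomorphism $\Xi:Q_0\to T$, equal to $\Phi$ on $\p Q_0$, which maps each $E_j$ onto $S_j$ by a homothety and satisfies $\Lip\Xi^{-1}\le Cd^{-26}$.
\end{lemma}

The basic piece of the construction is a PL map resembling the angle-preserving maps of \cite{HS}. Let $E'\subset E$ and $F'\subset F$ be squares inside rectangles of diameter at most $3$. Suppose that the sides of the squares, and their distances to $\p E$ and $\p F$, are at least $e$. Join corresponding corners and cut each of the resulting trapezoids along a diagonal. The \emph{elementary map} $E\to F$ is the homothety $E'\to F'$ in $E'$, and is affine on each of the eight triangles. It is bi-Lipschitz with constant $Ce^{-2}$. If $E=F$, it is the identity on the boundary.

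\begin{proof}[Proof of Proposition \ref{pr:glue}]
By scaling we may assume that $s=1$ and $Q=Q_0$. Let $d:=\theta^3$ and $W:=\sum_jw_j$.

\emph{Step 1: the cavities.} There are at most $\theta^{-4}$ pieces. By Cauchy--Schwarz, replacing each $s_j$ by $s_j+3d$ increases any partial sum of the $s_j^2$ by at most $C\theta$. By \eqref{eq:G}(a) and (b), Lemma \ref{le:pack} with $\tau^4=2\sqrt\theta$ packs squares of sides $s_j+3d$ in $T$. Let $S_j$ be the concentric squares of sides $s_j+d$, and let $\psi_j:S_j\to R_j$ be the maps given by the hypothesis.

Let $Q'$ be the square of side $1/2$ concentric with $Q_0$. Divide it into congruent rectangles $C_j$, arranged like the $R_j$. Let $E_j$ be the square of side $d$ at the centre of $C_j$, and let $\Xi$ be given by Lemma \ref{le:cav}.

\emph{Step 2: the material between the cavities.} The map $\psi_j\circ\Xi:E_j\to R_j$ has boundary speed at most $W/d$. Map each edge of the grid of $Q'$ evenly onto the corresponding edge of the grid of $R$. These maps have speed at most $2W/d$. An elementary map takes the pair $E_j\subset C_j$ to concentric squares of sides $1$ and $2$, where Lemma \ref{le:ring} applies. We obtain homeomorphisms $C_j\to R_j$ that agree on common edges and have stretch at most $Cd^{-5}W$ outside $E_j$. Together they form a homeomorphism $Q'\to R$.

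Now apply Lemma \ref{le:ring} to $Q'\subset Q_0$, with boundary values $b\circ\Phi$. This gives $F:Q_0\to R$, with stretch at most $Cd^{-5}\theta^{100}$ outside $\bigcup_jE_j$.

The map $F\circ\Xi^{-1}$ extends $b$. Outside $\bigcup_jS_j$ its stretch is at most $Cd^{-31}\theta^{100}=C\theta^7<1$. In $S_j$ its stretch is at most $(1+\ep)^2$ times that of $\psi_j$, which is less than $1$ for small $\ep$.
\end{proof}

\subsection{Proof of the preliminary lemmas}\label{se:aux}

\begin{proof}[Proof of Lemma \ref{le:pack}]
We use a theorem of Meir and Moser \cite{MM}: squares of largest side $x$ can be packed in a square of side $y>x$ if their total area is at most $x^2+(y-x)^2$.

The set $T$ contains a square of side $9/10$. Inside it we choose two disjoint square boxes. The first has side $3/10$ and receives the squares of side greater than $\tau$. The second has side $\sqrt A+\tau$, where $A$ is the total area of the squares with sides in $(\tau^4,\tau]$, and it receives those squares. The area wasted in the second box is at most $C\tau$.

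Remove from $T$ the second box and the squares of side greater than $\tau$. The latter have total perimeter at most $C/\tau$. Hence the cells of a grid of mesh $\tau^2$ that lie in the remaining set cover it up to an area $C\tau$. Fill these cells one after the other with the squares of side at most $\tau^4$. Until the squares run out, each cell receives an area of at least $(\tau^2-\tau^4)^2-\tau^8=\tau^4(1-2\tau^2)$. The total waste is therefore at most $C\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cav}]
Let $z_j$ be the preimage under $\Phi$ of the centre of $S_j$, and let $Z_j$ be the square of side $d/4$ centred at $z_j$. The tripled squares $3Z_j$ are disjoint and lie in $Q_0$. Let $\pi$ be a PL map with $\Lip\pi\le C$ which is the identity outside $\bigcup_j3Z_j$ and sends $Z_j$ to $z_j$. For $\ep_0$ small,
\[
\Phi':=\id+(\Phi-\id)\circ\pi
\]
is $2$-bi-Lipschitz. It equals $\Phi$ on $\p Q_0$, so it maps $Q_0$ onto $T$. It translates $Z_j$ to a square concentric with $S_j$, and an elementary map of the enlarged $S_j$ opens this square up to $S_j$.

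It remains to take $E_j$ to $Z_j$ inside $Q_0$. Let $e:=d^3/100$. Since $N\le d^{-2}/9$, we have $6Ne<d/100$. We can thus choose, one at a time, squares $E_j'\subset E_j$ of side $e$ whose triples have pairwise disjoint projections on each axis. Choose $Z_j'\subset Z_j$ in the same way. Now apply four families of elementary maps:
\begin{itemize}
\item shrink $E_j$ to $E_j'$ inside the enlarged $E_j$;
\item move it to the height of $Z_j'$, inside the vertical strip through $3E_j'$;
\item move it to $Z_j'$, inside the horizontal strip through $3Z_j'$;
\item enlarge $Z_j'$ to $Z_j$ inside $3Z_j$.
\end{itemize}
Within each family the supports have disjoint interiors. The whole composition is bi-Lipschitz with constant $Ce^{-8}d^{-2}=Cd^{-26}$.
\end{proof}

\section{Correcting the areas}\label{se:jac}

\begin{proposition}\label{pr:jac}
There is a universal $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Let $g$ be measurable on $Q_0$, with $|g-1|\le\delta$ and $\int_{Q_0}g=1$, and let $\mathcal D$ be a finite family of squares in $Q_0$. Then there is a PL homeomorphism $\Phi$ of $Q_0$ such that
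\[
\Lip(\Phi-\id)\le\delta^{1/2},\qquad|\Phi(D)|\ge(1-\delta^{200})\int_Dg\quad\text{for all }D\in\mathcal D.
\]
\end{proposition}

We begin with the construction of Alberti, Cs\"ornyei and Preiss \cite{ACP}, whose short proof we recall.

\begin{lemma}\label{le:ACP}
For every measurable $A\subset Q_0$ there is $v:Q_0\to\R^2$ with $\Lip v\le C$, $|v|\le C|A|^{1/2}$ and $\Div v\ge\chi_A$ a.e.
\end{lemma}

\begin{proof}
By approximation in $L^1$ and Ascoli's theorem, we may assume that $A$ is a union of $N$ squares of a grid of mesh $r$. Order their centres by setting $(x,y)\preceq(x',y')$ if $|y'-y|\le x'-x$. Remove chains with more than $\sqrt N$ elements for as long as possible. At most $\sqrt N$ chains are removed, and what remains is a union of at most $\sqrt N$ antichains.

The squares of a chain lie in a strip $|y-g_i(x)|\le r$, with $g_i$ $1$-Lipschitz. Rearranging the values at each $x$, we may assume that $g_1\le g_2\le\cdots$. Set $\tilde g_1:=g_1$ and $\tilde g_i:=\max\{g_i,\tilde g_{i-1}+2r\}$. These functions are $1$-Lipschitz. The corresponding strips have disjoint interiors and cover the original ones. Therefore
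\[
v_2(x,y):=\sum_i\min\{(y-\tilde g_i(x)+r)_+,2r\}
\]
is $\sqrt2$-Lipschitz and takes values in $[0,2|A|^{1/2}]$. Moreover $\p_yv_2\ge0$, and $\p_yv_2=1$ in the strips. Define $v_1$ from the antichains in the same way, exchanging $x$ and $y$.
\end{proof}

\begin{lemma}\label{le:field}
Let $|h|\le1$ in $Q_0$ and $0<\beta<1$. There is $V:Q_0\to\R^2$, with zero normal component on each side, such that $\Lip V\le C\beta^{-1/1000}$ and $\Div V\ge h-\int_{Q_0}h-\beta$ a.e.
\end{lemma}

\begin{proof}
Let $q:=2004$. By Bogovski\u\i's theorem \cite{Bo}, there is $V^0\in W^{1,q}_0(Q_0,\R^2)$ with $\Div V^0=h-\int h$ and $\|\nabla V^0\|_{L^q}\le C$. Extend it by zero. We use the Lipschitz truncation of \cite{AF}. For $\lambda\ge1$, the set $A\subset\R^2$ where the maximal function of $|\nabla V^0|$ exceeds $\lambda$ satisfies $|A|\le C\lambda^{-q}$, and $V^0$ is $C\lambda$-Lipschitz outside $A$. Let $V^1$ be a $C\lambda$-Lipschitz extension of $V^0|_{\R^2\setminus A}$.

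Every point of $\p Q_0$ is within $C\lambda^{-q/2}$ of a point outside $A\cup Q_0$, where $V^1$ vanishes. Hence $|V^1|\le C\lambda^{1-q/2}$ on $\p Q_0$. Let $v$ be given by Lemma \ref{le:ACP} for $A\cap Q_0$. For a large constant $C'$, the field $V^2:=V^1+C'\lambda v$ satisfies
\[
\Div V^2\ge h-\int h\ \text{ a.e.},\qquad\Lip V^2\le C\lambda,\qquad|V^2|\le C\lambda^{-1001}\ \text{ on }\p Q_0.
\]
Subtract $(1-x)V^2_1(0,y)+xV^2_1(1,y)$ from its first component, and the analogous expression from the second. This makes the normal components vanish and changes the divergence by at most $C\lambda^{-1001}$. It suffices to take $\lambda=C\beta^{-1/1000}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:jac}]
Let $\beta:=\delta^{300}$, $n:=\lceil1/\beta\rceil$ and $g_i:=1+\frac in(g-1)$. Define $e_0:=0$ and $e_{i+1}:=e_i+(e_i+4\beta)/n$, so that $e_i\le7\beta$ for $i\le n$. Starting from $\Phi_0=\id$, we construct bi-Lipschitz homeomorphisms $\Phi_i$ of $Q_0$ with
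\[
J_i:=\det\nabla\Phi_i\ge(1-e_i)g_i\quad\text{a.e.}
\]

Given $\Phi_i$, let $h:=\big((g-1)/g_i\big)\circ\Phi_i^{-1}$, so that $|h|\le2\delta$. Since $\int J_i=\int g_i=1$, we have $\int|J_i-g_i|\le2e_i$. It follows that
\[
\Big|\int h\Big|=\Big|\int\frac{g-1}{g_i}(J_i-g_i)\Big|\le4\delta e_i.
\]
Lemma \ref{le:field}, applied to $h/(2\delta)$, gives a field $V$ with $\Lip V\le C\delta^{7/10}$ and $\Div V\ge h-4\delta e_i-\beta$. The map $\id+V/n$ is injective and sends each side onto itself, so it is a homeomorphism of $Q_0$. Its Jacobian is at least
\[
1+\frac hn-\frac{4\delta e_i+2\beta}n.
\]
Since $(1+h/n)\circ\Phi_i=g_{i+1}/g_i$, the map $\Phi_{i+1}:=(\id+V/n)\circ\Phi_i$ satisfies the required bound.

At the end we have $J_n\ge(1-7\beta)g$ and $\Lip(\Phi_n-\id)\le C\delta^{7/10}$. The PL interpolants of $\Phi_n$ on regular triangulations satisfy the same Lipschitz bound, up to a constant factor, and preserve the sides. They converge uniformly to $\Phi_n$, so the areas of the images of the squares $D$ converge. Any sufficiently fine interpolant can be taken as $\Phi$.
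\end{proof}

\section{Proof of Theorem \ref{th:weight}}\label{se:ind}

\subsection{The budget}

Fix the exponents
\[
a:=10^{-6},\qquad\gamma:=\frac a{100},\qquad\alpha:=\frac{9\gamma}{10}.
\]
The function $G(x):=x/(1+x^\alpha)$ is increasing, concave and $1$-Lipschitz on $[0,\infty)$, and $G''(x)\le-\alpha x^{\alpha-1}/8$ for $0<x\le1$. To a pair $(R,\rho)$ we associate
\begin{equation}\label{eq:B}
M:=m+w^2,\quad f:=\frac M{\ell^2},\quad u:=\frac w{\sqrt M},\quad X:=M^{1-\gamma}w^{2\gamma}=u^{2\gamma}M,\quad B:=\ell^2G\Big(\frac M{\ell^2}\Big)+X.
\end{equation}
The first term of $B$ equals $M/(1+f^\alpha)$ and is increasing in $M$ and $\ell$. Since $f\le17$ and $u\le1$, we have $M/3\le B\le2M$. Theorem \ref{th:weight} is thus a consequence of the following statement.

\begin{proposition}\label{pr:budget}
There is a universal $K$ such that every pair $(R,\rho)$ fits in side $\sqrt{KB}$.
\end{proposition}

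In the proof we choose first $t_*$ small, then $f_0$ small, and finally $K$ large. The constants $C$ and $c$ do not depend on these choices. A subscript $j$ indicates the quantities \eqref{eq:B} for a piece $R_j\subset R$. We write $w_j=w_j^o+w_j^i$, where $w_j^o$ is the contribution of $\p R_j\cap\p R$. Then
\[
X_j\le M_j^{1-\gamma}(w_j^o)^{2\gamma}+M_j^{1-\gamma}(w_j^i)^{2\gamma}.
\]
These terms will be summed by H\"older's inequality, in the form
\begin{equation}\label{eq:Holder}
\sum_jx_j^{1-\gamma}y_j^{2\gamma}\le(\max_jx_j)^\gamma\Big(\sum_jx_j\Big)^{1-2\gamma}\Big(\sum_jy_j\Big)^{2\gamma}\le\Big(\sum_jx_j\Big)^{1-\gamma}\Big(\sum_jy_j\Big)^{2\gamma}.
\end{equation}

We prove the proposition for $\omega\le(3/2)^n$ by induction on $n$. By Lemma \ref{le:close}iii), for large $K$,
\begin{equation}\label{eq:base}
\omega\le1\quad\Longrightarrow\quad(R,\rho)\text{ fits in side }\sqrt{KB/2}.
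\end{equation}
If $f\ge f_0$, the conclusion follows from Lemma \ref{le:close}ii), since $\ell^2\le3B/f_0$. From now on we assume that $f<f_0$, and that the proposition holds for all pairs whose parameter $\omega$ is at most $2/3$ of that of $(R,\rho)$.

Consider the measure $\nu:=\rho\,dx+w\rho\,ds|_{\p R}$, of total mass $M$. For $t>0$ we introduce the concentration property
\begin{quote}
$P(t)$: there are at most $8t^{-a}$ squares of side $3\sqrt M/t$ whose union has $\nu$-measure at least $M/1000$.
\end{quote}
Let $t_1:=f^{1/(2+2a)}$. Then $\sqrt M/t_1=t_1^a\ell$, and $t_1\le t_*$ if $f_0$ is small. We call $(R,\rho)$ \emph{diffuse} if $u\le f^{2/5}$ and $P(t_1)$ fails, and \emph{concentrated} otherwise.

\subsection{The concentrated case}

\emph{Step 1: choice of the scale.} Let $t_0:=\max\{t_1,\min\{u^2,t_*\}\}$. Let $t$ be the first of the numbers $t_0,2t_0,4t_0,\dots$ such that $t\ge t_*$ or $P(t)$ fails. Then $t\le2t_*$, and one of the following occurs.
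\begin{enumerate}[(I)]
\item $P(t)$ fails and $t>t_0$. We mark the squares given by $P(t/2)$.
\item $P(t)$ fails and $t=t_0$. We mark no squares.
\item $P(t)$ holds, and so $t\ge t_*$. We mark the squares given by $P(t)$.
\end{enumerate}
In case (II) we have $u>f^{2/5}$. Indeed, either $t=t_1$ and the pair is not diffuse, or $u^2>t_1$. Consequently,
\begin{equation}\label{eq:II}
t\le\max\{t_1,u^2\}\le u^{6/5}\quad\text{in case (II)}.
\end{equation}
Set $\theta:=t^a$ and $d:=\sqrt M/t\le t_1^a\ell$.

\emph{Step 2: the cuts.} Lay out as many consecutive intervals of length $d$ as possible along the base of $R$. Over each of them choose a vertical segment crossing $R$ whose $\rho$-length is at most the average over that interval. These segments have total $\rho$-length at most $m/d\le t\sqrt M$. They divide $R$ into strips of width at most $3d$. We keep only the following segments:
\begin{itemize}
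\item those bounding a strip which meets a marked square or has $\nu$-measure greater than $\theta M/8$;
\item one within $3d$ of the middle, if the base is longer than $\ell/2$;
\item at most $C/\theta$ others, so that every column made of several strips has $\nu$-measure at most $\theta M/8$.
\end{itemize}
Do the same horizontally. The resulting grid has at most $C/\theta\le\theta^{-2}$ rows and columns. Its pieces $R_j$ satisfy $\ell_j\le2\ell/3$, so the induction hypothesis applies to them. Moreover $\sum_jw_j^i\le4t\sqrt M$.

Let $\nu_j:=\nu(R_j)=m_j+ww_j^o$ and $N_j:=\nu_j+2ww_j^i+(w_j^i)^2$. Then
\begin{equation}\label{eq:N}
M_j\le N_j,\qquad\sum_j(N_j-\nu_j)\le CtM,\qquad\sum_j\nu_j=M.
\end{equation}
Call a piece \emph{large} if $\nu_j>\theta M/8$, and \emph{marked} if it meets a marked square. Pieces of either kind have $\ell_j\le3d$. There are fewer than $8/\theta$ large pieces and at most $C/\theta$ marked ones. In cases (I) and (III) the marked pieces have total $\nu$-measure at least $M/1000$. In cases (I) and (II) the large pieces have total $\nu$-measure less than $M/1000$, because $P(t)$ fails.

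From \eqref{eq:Holder} and \eqref{eq:N} we obtain
\begin{equation}\label{eq:X}
\sum_jX_j\le(1+Ct)\Big(\frac{\max_jN_j}M\Big)^\gamma X+Ct^{2\gamma}M.
\end{equation}
Let $\eta:=(2+a)\alpha$ and $\eta':=(2+2a)\alpha$. Then
\begin{equation}\label{eq:exp}
\tfrac53\gamma<\eta<\eta'<2\gamma<\tfrac a{10},\qquad B\ge(1-f^\alpha)M+X\ge(1-t^{\eta'})M+X.
\end{equation}

\emph{Step 3: the surplus in cases \textup{(I)} and \textup{(II)}.} Here $\max_jN_j\le M/500$. The first term in \eqref{eq:X} is therefore at most $(1-\gamma)X$ when $t_*$ is small. In case (II) this saves $\gamma u^{2\gamma}M\ge\gamma t^\eta M$, by \eqref{eq:II}.

In case (I), let $N^*\ge M/1000$ be the sum of the $N_j$ over the marked pieces. The sum of their $\ell_j^2$ is at most $CMt^{-2-a}$. By the concavity of $G$,
\[
\sum_{\text{marked}}\ell_j^2G\Big(\frac{N_j}{\ell_j^2}\Big)\le\frac{N^*}{1+(ct^{2+a})^\alpha}\le N^*-ct^\eta M.
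\]
For all other pieces we use $G(x)\le x$. In both cases, \eqref{eq:N}--\eqref{eq:exp} give
\[
\sum_jB_j\le B-ct^\eta M+Ct^{\eta'}M\le B-2\theta^{1/10}M,
\]
provided that $t_*$ is small. We set $s_j^2:=KB_j$.

\emph{Step 4: the surplus in case \textup{(III)}.} For the large and the marked pieces we use Lemma \ref{le:close}ii) and set $s_j:=Cd$. The sum of these $s_j^2$ is at most $Ct_*^{-3}M$, which is less than $10^{-4}KM$ for large $K$. For the remaining pieces we set $s_j^2:=KB_j$. By \eqref{eq:N}--\eqref{eq:exp}, the sum of their $B_j$ is at most
\[
(1-10^{-3}+Ct^{2\gamma})M+X\le B-M/2000.
\]

\emph{Step 5: gluing.} Let $T$ be a square of side $s:=\sqrt{KB}$, so that $KM/3\le s^2\le2KM$. Condition \eqref{eq:G}(a) follows from Steps 3 and 4.

If $s_j^2=KB_j$ and $R_j$ is not large, then $s_j^2\le2K(\theta/8+Ct)M\le\theta s^2$. The other pieces contribute at most $KM/400$ to $\sum_js_j^2$. This proves \eqref{eq:G}(b).

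Finally, $\sum_jw_j\le(u+4t)\sqrt M$. If $t<t_*$ then $u\le\sqrt t$, and \eqref{eq:G}(c) follows because $\theta^{100}=t^{1/10000}$. If $t\ge t_*$, it follows by taking $K$ large.

Proposition \ref{pr:glue}, with $b$ an even parametrization of $\p R$, now shows that $(R,\rho)$ fits in side $s$.

\subsection{The diffuse case}

Set $\theta:=t_1^a$ and $\delta:=f^{\gamma/100}$. Then $f^{a/2}\le\theta\le f^{33\gamma}$, so $\theta$ is much smaller than $\delta$. The shortest side of $R$ exceeds $\theta\ell$, since otherwise $P(t_1)$ would hold.

We identify $R$ with $Q_0$ by a diagonal affine map. In this subsection, distances, areas and integrals refer to $Q_0$. The quantities \eqref{eq:B}, the parameter $\omega$, and all $\rho$-lengths still refer to $R$. Let $p$ be the multiple of $\rho$ with $\int_{Q_0}p=1$. A horizontal or vertical segment $e$ satisfies
\begin{equation}\label{eq:conv}
\rho\text{-length of }e\ \le\ \theta^{-1}\sqrt{fM}\int_ep\,ds.
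\end{equation}
We say that a disc $\Delta(z,\sigma)$, with $z\in Q_0$ and $0<\sigma\le1$, is \emph{bad} if some function $\zeta$ vanishing outside it satisfies
\begin{equation}\label{eq:bad}
|\zeta|\le1,\qquad\Lip\zeta\le\frac1{\theta\sigma},\qquad\int_{Q_0}(p-1)\zeta>\delta\sigma^2.
\end{equation}
Fix $r_0\in(0,1/100)$ with $2r_0\omega\le1$.

\medskip
\emph{Step 1: the subdomains.} We construct a finite partition of $Q_0$ into dyadic squares $D$, of sides $r_D$, which we call \emph{cells}. We also construct a PL homeomorphism $H$ of $Q_0$ with $\Lip(H-\id)\le C\theta^3$. They will have the following properties.
\begin{enumerate}[(C1)]
\item $\int_Dp\circ H=(1+O(\delta))r_D^2$.
\item The integral of $p\circ H$ over a union of at most $8/\theta$ rectangles in $D$, with sides at most $2\theta^2r_D$, is at most $r_D^2/900$.
\item $\int_{\p D\setminus\p Q_0}p\circ H\,ds\le C\theta^{-3}r_D$, and $r_D\ge c$ if $D$ meets $\p Q_0$.
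\item The sides of two cells that meet differ by a factor of at most $2$.
\end{enumerate}

If some disc of radius at least $1/100$ is bad, we take the single cell $Q_0$ and $H=\id$. Then (C2) follows from the failure of $P(t_1)$, and the other properties are trivial.

Otherwise, define the $1$-Lipschitz function
\[
\lambda(x):=\max\Big\{r_0,\ \frac1{100}-\dist(x,\p Q_0),\ \sup_{\Delta(z,\sigma)\text{ bad}}(\sigma-|x-z|)\Big\}\le\frac1{100}.
\]
The cells are the maximal dyadic squares with $100r_D\le\min_D\lambda$. Then $100r_D\le\lambda\le300r_D$ in $D$. This gives (C4) and the second part of (C3). If $\lambda(z)<\sigma\le1$, the disc $\Delta(z,\sigma)$ is not bad. Testing with a cut-off function, we find that
\begin{equation}\label{eq:mass}
\int_{Q_0\cap\Delta(z,\sigma/2)}p\le C\sigma^2\qquad\text{if }\lambda(z)<\sigma\le1.
\end{equation}

The corners of the cells divide their boundaries into \emph{edges}, and each vertex belongs to at most four edges. We move each vertex by a random vector. Its coordinates are independent and uniform in $[-\theta^3r,\theta^3r]$, where $r$ is the smallest side of an adjacent cell. On $\p Q_0$ we suppress the normal components. Triangulate each cell from its centre, keep the centres fixed, and let $H$ be affine on the triangles. Then $\Lip(H-\id)\le C\theta^3$, and $H$ is a homeomorphism of $Q_0$.

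Let $e\not\subset\p Q_0$ be an edge of $D$. At each point of $e$, the displacement normal to $e$ has a probability density bounded by $C/(\theta^3r_D)$. By Fubini's theorem and \eqref{eq:mass}, the expectation of $\int_ep\circ H\,ds$ is at most $C\theta^{-3}r_D$. Now fix the vertices one at a time. By Markov's inequality, this can be done so that the conditional expectation for each adjacent edge grows by a factor of at most $5$. Each edge is affected twice, and (C3) follows.

To prove (C1) and (C2), take $z\in D$ and $\sigma=2\lambda(z)$, so that $\Delta(z,\sigma)$ is not bad. The function $\chi_{H(D)}$ lies between two functions $\zeta^\pm$ which satisfy the first two conditions in \eqref{eq:bad} and have integrals $(1+O(\theta))r_D^2$. As $p\ge0$, this gives (C1). Likewise, the characteristic function of the image of a union as in (C2) lies below such a function with integral at most $C\theta r_D^2$. The integral in (C2) is therefore at most $C\delta r_D^2$.

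\medskip
\emph{Step 2: the pieces.} From now on the cells and their pieces carry the weight $\tilde\rho:=\rho\circ H$. In the metric of $R$ we have $\Lip H\le1+C\theta^2$.

Let $k:=\lfloor\theta^{-2}\rfloor$. Cut each cell by a $k\times k$ grid whose lines lie within $\theta r_D/k$ of those of the uniform grid. By averaging, we can choose the lines so that the integral of $p\circ H$ along them is at most $C\theta^{-3}r_D$. Let $R_j$ denote the pieces of all the cells. By (C3), \eqref{eq:conv} and $u\le f^{2/5}$,
\begin{equation}\label{eq:wires}
\sum_{R_j\subset D}w_j^i\le f^{0.499}r_D\sqrt M,\qquad\sum_{R_j\subset D}w_j\le Cf^{2/5}r_D\sqrt M,\qquad\sum_jw_j^o\le(1+C\theta)w.
\end{equation}

The induction hypothesis applies to every $(R_j,\tilde\rho)$. Call a cell \emph{tiny} if $r_D\le r_0$. The pieces of a tiny cell have $\omega_j\le1$. Set $b_j:=(1-\delta)B_j$ for those pieces, and $b_j:=B_j$ for all the others. By \eqref{eq:base} and the induction hypothesis, $(R_j,\tilde\rho)$ fits in side $s_j:=\sqrt{Kb_j}$.

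For $R_j\subset D$, let $q_j:=(r_D/k)^2$ and $y_j:=m_j/(mq_j)$. Then
\begin{equation}\label{eq:y}
\sum_jq_j=1,\qquad\sum_jq_jy_j=1+O(\theta),\qquad\ell_j^2=(1+O(\theta))\ell^2q_j.
\end{equation}

\medskip
\emph{Step 3: the density splits unevenly.} We claim that either the tiny cells cover at least half of $Q_0$, or
\begin{equation}\label{eq:dev}
\sum_jq_j|y_j-1|\ge c\delta.
\end{equation}
Let $A_j:=H(R_j)$. Suppose that $\Delta(z,\sigma)$ is bad, that the sets $A_j$ meeting it have diameter at most $C\theta^2\sigma$, and that $\int_{Q_0\cap\Delta(z,2\sigma)}p\le C\sigma^2$. The function $\zeta$ in \eqref{eq:bad} oscillates by at most $C\theta$ on each of these sets. Hence
\begin{equation}\label{eq:loc}
\sum_{A_j\subset\Delta(z,2\sigma)}\Big|\int_{A_j}(p-1)\Big|\ge(\delta-C\theta)\sigma^2\ge\frac{\delta\sigma^2}2.
\end{equation}
When there is a single cell, this applies to a disc of radius at least $1/100$.

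Suppose now that there are several cells and that the tiny ones cover less than half of $Q_0$. Then $\lambda(x)$ is given by the supremum in its definition on a set of area at least $1/4$. Each point $x$ of this set lies in a bad disc with $\sigma-|x-z|>\lambda(x)/2$. In that disc $\lambda\le4\sigma$. Hence \eqref{eq:loc} applies, the bound on $p$ being \eqref{eq:mass} with radius $5\sigma$. By Vitali's covering lemma, we can select such discs with disjoint doubles and with $\sum\sigma^2\ge c$.

In both situations $\sum_j|\int_{A_j}(p-1)|\ge c\delta$. Since $|A_j|=(1+O(\theta))q_j$ and $\int_{A_j}p=(1+O(\theta))q_jy_j$, the claim follows.

\medskip
\emph{Step 4: the surplus.} By \eqref{eq:y} and the properties of $G$,
\[
\ell_j^2G\Big(\frac{M_j}{\ell_j^2}\Big)\le(1+C\theta)\ell^2q_jG(fy_j)+w_j^2,
\]
and, for all $y\ge0$,
\[
G(fy)\le G(f)+fG'(f)(y-1)-cf^{1+\alpha}\min\{|y-1|,|y-1|^2\}.
\]
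By \eqref{eq:wires}, $\sum_jw_j^2\le Cf^{4/5}M$. To sum the $X_j$, we apply \eqref{eq:Holder} once to all the $w_j^o$, and separately in each cell to the $w_j^i$. This gives
\[
\sum_jX_j\le(1+C\theta)X+Cf^{0.99\gamma}M.
\]
Altogether,
\[
\sum_jB_j\le B+Cf^{0.99\gamma}M-cf^\alpha M\sum_jq_j\min\{|y_j-1|,|y_j-1|^2\}.
\]
If \eqref{eq:dev} holds, the last sum is at least $c\delta^2$, by Cauchy--Schwarz. If the tiny cells cover half of $Q_0$, then $\sum_jb_j\le\sum_jB_j-c\delta M$, by (C1). Since $\delta^2f^\alpha=f^{0.92\gamma}$, in either case we obtain, for small $f_0$,
\begin{equation}\label{eq:surplus}
\sum_jb_j\le B-cf^{0.92\gamma}M.
\end{equation}

\medskip
\emph{Step 5: giving each cell its area.} In a cell $D$ we have $f_j\le Ck^2f\le f^{9/10}$. By \eqref{eq:wires} and \eqref{eq:Holder} we also have $\sum_{R_j\subset D}X_j\le Cf^{0.8\gamma}Mr_D^2$. Together with (C1), this shows that
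\[
b_D:=\sum_{R_j\subset D}b_j+\theta^{1/20}Mr_D^2=(1+O(\delta))Mr_D^2.
\]
Let $b_*:=\sum_Db_D$, and let $g:=b_D/(b_*r_D^2)$ in $D$. Then $\int g=1$ and $|g-1|\le\delta^{1/2}$. Proposition \ref{pr:jac}, with $\delta^{1/2}$ in place of $\delta$, gives a homeomorphism $\Phi$ with $\Lip(\Phi-\id)\le\ep_0$. Set
\[
s^2:=\frac{Kb_*}{1-\delta^{100}}=(1+O(\delta))KM,\qquad T_D:=s\Phi(D).
\]
The sets $T_D$ are near-squares of sides $sr_D$. They tile $sQ_0$, and $|T_D|\ge Kb_D$.

We check \eqref{eq:G} for $(D,\tilde\rho)$ and $T_D$. Condition (a) follows from the definition of $b_D$, and condition (c) from \eqref{eq:wires}. If $s_j^2>\theta s^2r_D^2$, then $m_j>\theta Mr_D^2/4$, because $s_j^2\le2K(m_j+w_j^2)$. By (C1) there are at most $8/\theta$ such pieces, and (b) follows from (C2).

Parametrize each edge $e$ of the partition evenly, with respect to $\tilde\rho$, by the segment $se$. Transport this parametrization to $s\Phi(e)$. We obtain boundary maps $\p T_D\to\p D$ that agree on common edges. By (C4) and \eqref{eq:wires}, their speed is at most $Cf^{2/5}\le\theta^{100}$. Proposition \ref{pr:glue} extends them to the sets $T_D$. The extensions form a PL homeomorphism $\psi:sQ_0\to R$ whose stretch with respect to $\tilde\rho$ is less than $1$.

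With respect to $\rho$, the map $H\circ\psi$ has stretch less than $1+C\theta^2$ and boundary speed at most $Cf^{2/5}\le c_0$. After a dilation, Lemma \ref{le:close}i) shows that $(R,\rho)$ fits in side $s':=(1+C\theta^2)s+Cw$. Finally, $\delta^{100}=f^\gamma$ and $\theta^{1/20}\le f^\gamma$, so \eqref{eq:surplus} gives
\[
s'^2\le K\Big(\sum_jb_j+Cf^\gamma M\Big)\le KB.
\]
This completes the induction, and with it the proofs of Proposition \ref{pr:budget} and Theorem \ref{th:weight}. \qed

\section{Proof of Theorem \ref{th:main}}\label{se:smooth}

Let $R$ be a square containing $E$ in its interior, and let $\ep'>0$. Choose a Lipschitz weight $\rho:R\to(0,1]$ which equals $1$ in a neighbourhood of $E$ and satisfies $m+w^2\le|E|+\ep'$. Theorem \ref{th:weight} gives a PL homeomorphism $\psi:S\to R$, where $S$ is a square with $|S|\le C(|E|+\ep')$. It satisfies $|\nabla\psi|\le1$ a.e.\ near $\overline\Omega$, for some polygonal open set $\Omega$ with $\psi^{-1}(E)\subset\Omega$ and $\overline\Omega\subset\operatorname{Int}S$. It remains to smooth $\psi$ in $\Omega$. The argument is classical; see \cite{MP} for finer results.

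\emph{Step 1: the edges.} Let $Y$ be the set of vertices of the triangulation of $\psi$. Choose a Lipschitz function $d$, smooth and positive outside $Y$, with $d\le\dist(\cdot,Y)$ everywhere and with equality near $Y$. Given a mollifier $\chi$ supported in the unit disc, set
\[
\psi_\eta(y):=\int\psi(y-\eta d(y)z)\chi(z)\,dz.
\]
This map is smooth in $\Omega\setminus Y$. For small $\eta$, the disc $\Delta(y,\eta d(y))$ meets at most two triangles, and these share an edge. The corresponding gradients differ by a matrix of rank at most one, so the determinant is affine on the segment joining them. Since $\nabla\psi_\eta(y)$ is within $O(\eta)$ of that segment, we have $\det\nabla\psi_\eta>0$ and $|\nabla\psi_\eta|\le3/2$ for small $\eta$.

\emph{Step 2: the vertices.} Near a vertex, which we take to be $0$ with $\psi(0)=0$, the map $\psi_\eta$ is $1$-homogeneous. In complex notation,
\[
\psi_\eta(re^{i\sigma})=re^{U(\sigma)+i\Theta(\sigma)},
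\]
where $\Theta'>0$, and $U$ and $\Theta-\sigma$ are smooth and periodic. In an arbitrarily small disc we replace this map by
\[
r\lambda(r)\exp\Big(i\sigma+\tau(r)\big(U(\sigma)+i(\Theta(\sigma)-\sigma)\big)\Big).
\]
As $r$ decreases, $\lambda$ first goes from $1$ to a small constant $\lambda_0$, with $0\le r\lambda'\le\lambda$ and $\tau=1$. After that, $\tau$ goes from $1$ to $0$, with $|r\tau'|$ small. The new map is linear near $0$. Its Jacobian has the sign of
\[
\Big(1+\frac{r\lambda'}\lambda+r\tau'U\Big)\big(1-\tau+\tau\Theta'\big)-r\tau'\tau U'(\Theta-\sigma),
\]
which is positive when $|r\tau'|$ is small enough. Its gradient has norm at most $3$ in the first region, and also in the second if $\lambda_0$ is small.

We have obtained a smooth map $\tilde\psi$ in $\Omega$, with $\det\nabla\tilde\psi>0$ and $|\nabla\tilde\psi|\le3$, which is uniformly as close to $\psi$ as we wish. Let $O$ be an open neighbourhood of $E$ with $\overline O\subset\psi(\Omega)$. The degree of $\tilde\psi$ in $\Omega$ equals $1$ at every point of $O$, so each such point has exactly one preimage. Hence $\varphi:=3\tilde\psi^{-1}$ is a smooth expanding embedding of $O$ in a square of area $9|S|$. Taking $\ep'$ small proves the first assertion of Theorem \ref{th:main}. The second follows with $E=\overline U$. \qed

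\end{document}
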